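\documentclass[letterpaper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{titlesec}
\usepackage[colorlinks=true]{hyperref}
\titleformat{\section}[block]{\normalfont\filcenter\large\scshape}{\thesection.}{.7em}{}
\titleformat{\subsection}[runin]{\normalfont\itshape}{\bfseries\thesubsection.}{.5em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
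\newcommand{\eps}{\varepsilon}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}

\title{\scshape Sharp classical certification for the Sachdev--Ye--Kitaev model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic classical polynomial-time algorithm which certifies the largest eigenvalue of the Sachdev--Ye--Kitaev (SYK) Hamiltonian, from above and from below, up to a factor $1\pm o(1)$. It works for every fixed even interaction order $q\geqslant4$, and the case $q=4$ answers two questions of Hastings and O'Donnell. The algorithm computes the norms of three explicit matrices. We prove that any couplings, random or not, for which these norms are $N^{o(1)}$ have the same limiting ground state energy as the Gaussian model, and the same limiting free energy at every temperature. The proof replaces Gaussian integration by parts with a deterministic formula valid in operator norm. It rests on a fermionic operator estimate which involves the operator norm of the couplings in place of their Hilbert--Schmidt norm.
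\end{abstract}

\section{Introduction and main results}

The Sachdev--Ye--Kitaev model grew out of the random quantum magnet of \cite{SY93} and received its present form in \cite{Kit15}. For even $N$ and even $q\geqslant4$, it couples every $q$-tuple among $N$ Majorana fermions:
\begin{equation}\label{eq:syk}
H_q=\binom Nq^{-\frac12}\sum_{|A|=q}J_A\Gamma_A,
\qquad
\Gamma_A=\ii^{q/2}\gamma_{i_1}\cdots\gamma_{i_q}\quad\text{for }A=\{i_1<\dots<i_q\},
\end{equation}
with independent standard Gaussian couplings $J_A$. The model is strongly interacting, yet it is solvable at large $N$ because its two-point function obeys a closed Schwinger--Dyson equation \cite{MS16}.

Much of this picture is now rigorous. The largest eigenvalue was shown to be $O(\sqrt N)$ in \cite{FTW19}, and lower bounds of the same order followed in \cite{HO22,ACKK25}. The free energy was computed at high temperature in \cite{GPSZ26}, and at all temperatures by He \cite{He26}. The latter work also proves that $\lambda_{\max}(H_q)/\sqrt N$ converges almost surely to a constant $\kappa_q$, with $\kappa_4\approx0.325$; see \cite{BKM26} for growing $q$. For $q=4$, Schmidhuber and Zlokapa \cite{SZ26} gave a classical polynomial-time algorithm whose estimates of thermal expectations are correct with high probability.

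These results describe typical couplings, and do not tell whether a given instance is typical. A \emph{certification} algorithm reads $J$ and either asserts a bound on $\lambda_{\max}(H_q)$ or gives up. Its assertions must be correct for every $J$, and on Gaussian input it may give up only with probability $o(1)$. For $q=4$, Hastings and O'Donnell \cite{HO22} certified the upper bound $(1+\sqrt6)^{1/2}\sqrt N$, about $5.7$ times the true value, by a sum-of-squares relaxation. They also certified a lower bound $c\sqrt N$ by a \emph{quantum} algorithm, and \cite{BCD24} gives such an algorithm for general $q$. Two questions were left open in \cite[Section 1.5]{HO22}:
\begin{enumerate}
\item Can a lower bound of order $\sqrt N$ be certified by an efficient classical algorithm?
\item Can an efficient algorithm, quantum or classical, certify the value up to a factor $1\pm o(1)$, from above or below or both?
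\end{enumerate}
We answer both affirmatively, with a single classical algorithm, for every even $q\geqslant4$. For $q\geqslant6$ we are not aware of an earlier efficient certificate even for an upper bound of order $\sqrt N$. Related work on sum-of-squares certificates for random Hamiltonians includes \cite{Has24,KN25}. Classical spin glasses are expected to behave differently: for the Sherrington--Kirkpatrick model there is strong evidence that no efficient certificate reaches the true constant \cite{BKW20,GJJPR20}.

Our starting point is the method by which Benigni and Cipolloni \cite{BC26} prove local laws for $H_q$. They use Gaussian integration by parts to obtain a closed differential equation, whose error is small because few pairs of terms anticommute. To avoid losing the dimension $2^{N/2}$, they deduce from \cite{Chr24,Vis26} the fermionic estimate
\begin{equation}\label{eq:HS}
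\Big\|\sum_{|A|=q}J_A\Gamma_A\Big\|\leqslant C_qN^{\frac q4}\Big(\sum_{|A|=q}J_A^2\Big)^{\frac12};
\end{equation}
see also \cite{ACKK25}. We follow this plan with the Heisenberg evolution in place of the resolvent, and both steps have to change. First, \eqref{eq:HS} only gives $\|H_q\|=O(N^{q/4})$. We prove a version with an operator norm on the right-hand side. It is sharp up to $N^\eps$ on Gaussian couplings, and it controls every tensor network built from $J$ and $\gamma$. Second, a fixed $J$ offers no expectation in which to integrate by parts. We show that the formula nevertheless holds in operator norm for every coupling which lies on a cycle of the network. A priori this requires one condition for each cycle length. Anticommutation reduces all of them to the lengths two and four, which is why one polynomial-time test gives a vanishing error.

Several known ideas enter the proof. Bounding an odd fermionic operator by its anticommutator goes back to Bell \cite{Bel62} and underlies \cite{HO22,Chr24,Vis26}. We extend this to matrix coefficients by combining the trace identity in Rosset's proof of the Amitsur--Levitzki theorem \cite{Ros76} with an estimate of pairings in the manner of Buchholz \cite{Buc01}. Our treatment of tensors of odd order is the Cauchy--Schwarz device used in \cite{HSS15}. The leading diagrams are the usual melonic ones \cite{MS16,BNT19}. The principle that a few small graphs control all others is that of quasirandom graphs \cite{CGW89}.

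\subsection{Definition of the model and of the certificate}
Fix an even $q\geqslant4$; all constants may depend on it. The $\gamma_i$ are Hermitian matrices of size $2^{N/2}$ with $\{\gamma_i,\gamma_j\}=2\delta_{ij}$. We write $\|\cdot\|$ for the operator norm, $\tr$ for the normalized trace and $[N]=\{1,\dots,N\}$. From now on the $J_A$ in \eqref{eq:syk} are arbitrary real numbers, extended to an antisymmetric tensor on $[N]^q$. We also use the extensive normalization
\[
H=\Big(\frac{(q-1)!}{2^qN^{q-1}}\Big)^{\frac12}\sum_{|A|=q}J_A\Gamma_A,
\qquad
p_N(\beta)=\frac1N\log\tr\e^{-\beta H},
\]
so that $H_q/\sqrt N=(1+o(1))\sqrt{q2^q}\,H/N$. For Gaussian couplings, \cite{He26} proves that the limits
\begin{equation}\label{eq:He}
p_q(\beta)=\lim_{N\to\infty}\E\,p_N(\beta),
\qquad
\kappa_q=\sqrt{q2^q}\lim_{\beta\to\infty}\frac{p_q(\beta)}\beta
\end{equation}
exist, and expresses them through the Schwinger--Dyson equation. We use this result only to identify our limits.

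For a polynomial $F(J)$, let $\overline F$ be its mean under Gaussian couplings. This is an explicit constant, given by Wick's formula.

\begin{definition}\label{def:K}
Let $m=\frac q2-1$. For $a,b\in[N]$ define the matrices
\[
U_{ab}=N^{-\frac q4}\big(J_{ab\bk\bl}\big)_{\bk,\bl\in[N]^m},
\qquad
V_{ab}=\sum_{e=1}^N\Big(U_{ae}\otimes U_{eb}-\overline{U_{ae}\otimes U_{eb}}\Big),
\]
and let $U=(U_{ab})$ and $V=(V_{ab})$ be the corresponding block matrices. For $W\in\{U,V\}$ put $\cT_W=\sum_{a,b}W_{ab}\otimes W_{ab}$. Finally, set
\[
K(J)=\max\Big\{\|U\|,\ \big\|\cT_U-\overline{\cT_U}\big\|,\ \big\|\cT_V-\overline{\cT_V}\big\|\Big\}.
\]
\end{definition}

Up to sign and scaling, $U$ is the tensor $J$ written as a square matrix. The largest of the three matrices has size $N^{2q-4}$. The proof of the next lemma is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:gauss}
For Gaussian couplings and every $p\geqslant1$, we have $(\E K(J)^p)^{1/p}\leqslant C_p\sqrt{\log N}$ and $\E\|H\|^2\leqslant CN^2$.
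\end{lemma}

Our first main result involves no randomness.

\begin{theorem}\label{thm:det}
Along any sequence of even $N\to\infty$, let $J=J^{(N)}$ be real couplings with $K(J)\leqslant N^{o(1)}$. Then $p_N(\beta)\to p_q(\beta)$ for every $\beta>0$, and
\[
\frac{\lambda_{\max}(H_q)}{\sqrt N}\to\kappa_q,
\qquad
\frac{\lambda_{\min}(H_q)}{\sqrt N}\to-\kappa_q.
\]
\end{theorem}

The hypothesis can be checked efficiently, and this answers the two questions above.

\begin{theorem}\label{thm:cert}
For every even $q\geqslant4$ there are a sequence $\eps_N\to0$ and a deterministic classical algorithm, running in time $N^{O(q)}$, with the following properties.
\begin{enumerate}
\item[(i)] Every real input $J$ that it accepts satisfies
\[
(\kappa_q-\eps_N)\sqrt N\leqslant\lambda_{\max}(H_q)\leqslant(\kappa_q+\eps_N)\sqrt N,
\]
and the same bounds hold for $-\lambda_{\min}(H_q)$.
\item[(ii)] It accepts Gaussian couplings with probability $1-o(1)$.
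\end{enumerate}
\end{theorem}

\begin{remark}
The sequence $\eps_N$ does not depend on $J$. It comes from a compactness argument, and we obtain no explicit rate. The algorithm certifies the lower bound without producing a state that attains it.
\end{remark}

Universality for independent couplings is known from \cite{AGK25}. Theorem~\ref{thm:det} shows that very little independence is needed.

\begin{corollary}\label{cor:moments}
Let the couplings be random, and suppose that their joint moments up to order $k_N$ agree with the Gaussian ones, where $k_N\to\infty$ arbitrarily slowly. Then the limits in Theorem~\ref{thm:det} hold in probability.
\end{corollary}

We also state separately the simplest case of our replacement for \eqref{eq:HS}.

\begin{theorem}\label{thm:op}
Let $\|J\|_{\mathrm{sq}}$ be the operator norm of $J$ as an $N^{q/2}\times N^{q/2}$ matrix. For every $\eps>0$ and every real antisymmetric $J$,
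\[
\Big\|\sum_{|A|=q}J_A\Gamma_A\Big\|\leqslant C_\eps N^{\frac{q+2}4+\eps}\|J\|_{\mathrm{sq}}.
\]
Equivalently, $\|H_q\|\leqslant C_\eps N^{\frac12+\eps}\|U\|$.
\end{theorem}

\section{Proof of the certification theorem}\label{sec:cert}

Unless stated otherwise, $J$ is a sequence with $K(J)\leqslant N^{o(1)}$. We write $X\prec\Lambda$ if $\|X\|=O(N^\eps\Lambda)$ for every $\eps>0$. We write $X\approx X'$ if $\|X-X'\|=O(N^{-c})$ for some $c>0$. For formal power series this is meant coefficient by coefficient, and $c$ may depend on the coefficient.

It is convenient to give each factor of a product its own \emph{species} of fermions. Let $\gamma_i^l$, for $l\geqslant1$ and $i\in[N]$, satisfy $\{\gamma_i^l,\gamma_j^{l'}\}=2\delta_{ij}\delta_{ll'}$. The following comparison is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:species}
Let $X=\sum_{\bi}\Theta_{\bi}\gamma^1_{i_1}\cdots\gamma^f_{i_f}$ with $\Theta_{\bi}\in\mathbb C$.
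\begin{enumerate}
\item[(i)] Replacing two factors $\gamma^l_{i_l},\gamma^{l'}_{i_{l'}}$ by $\delta_{i_li_{l'}}$ does not increase the norm.
\item[(ii)] For any species $s_1,\dots,s_f$, distinct or not, $\|\sum_{\bi}\Theta_{\bi}\gamma^{s_1}_{i_1}\cdots\gamma^{s_f}_{i_f}\|\leqslant C_f\|X\|$.
\end{enumerate}
\end{lemma}

\begin{definition}
A \emph{diagram} is a finite multigraph with two kinds of vertices: \emph{nodes}, which have $q$ ordered half-edges, and numbered \emph{leaves}, which have one. Unattached half-edges are called \emph{legs}, and a diagram without legs is \emph{closed}. Label the edges and legs by elements of $[N]$. Place the tensor $\sJ=N^{-(q-1)/2}J$ at each node and $\gamma^l$ at the $l$-th leaf. Multiply, and sum over the labels of the edges. The resulting array, indexed by the labels of the legs, is the \emph{value} $Z_\alpha$ of the diagram $\alpha$.

We also allow components without vertices: a \emph{wire} has two legs and value $\delta_{ij}$, and a \emph{circle} has value $N$. We write $c(\alpha)$ for the number of components, and set $Y_\alpha=N^{-c(\alpha)}Z_\alpha$ when $\alpha$ is closed.
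\end{definition}

Diagrams stay fixed as $N\to\infty$. The norm of $Z_\alpha$ does not depend on the orderings, and $Z_\alpha=0$ if some node carries a loop. Our first input is proved in Section~\ref{sec:norm}.

\begin{proposition}\label{pro:norm}
For every closed diagram $\alpha$ with $v$ nodes, every $\eps>0$ and every $J$, we have $\|Y_\alpha\|\leqslant C_{\alpha,\eps}N^\eps\|U\|^v$.
\end{proposition}

Thus $Y_\alpha\prec1$. Let $B$ be the value of a connected diagram with at least one leg. Gluing two copies of it and using Lemma~\ref{lem:species}(ii), we get
\begin{equation}\label{eq:rowcol}
\sum_{\bi}B_{\bi}^*B_{\bi}\prec N,\qquad\sum_{\bi}B_{\bi}B_{\bi}^*\prec N.
\end{equation}

For distinct nodes $u,w$, the \emph{contraction} $\cC_{uw}Y_\alpha$ is obtained from $Y_\alpha$ by replacing the factors at $u$ and $w$ with
\begin{equation}\label{eq:cov}
\overline{\sJ_{\bi}\sJ_{\bj}}=N^{1-q}\sum_{\sigma\in S_q}\sgn(\sigma)\prod_{a=1}^q\delta_{i_aj_{\sigma(a)}}.
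\end{equation}
Our second input, proved in Section~\ref{sec:ibp}, is the deterministic integration by parts formula.

\begin{proposition}\label{pro:ibp}
If the node $u$ lies on a cycle of the closed diagram $\alpha$, then $Y_\alpha\approx\sum_{w\neq u}\cC_{uw}Y_\alpha$, where $w$ runs over the other nodes.
\end{proposition}

By Lemma~\ref{lem:species}(ii), both propositions and \eqref{eq:rowcol} remain true when every leaf carries the original fermions $\gamma_i$. We use them in this form for the rest of the section. Exchanging two neighbouring leaves in a product then changes the sign, and adds twice the diagram in which these leaves are replaced by an edge.

We begin with the closed equation. Put $\cL=\ii[H,\cdot\,]$ and $\gamma_{\bk}=\gamma_{k_1}\cdots\gamma_{k_{q-1}}$. Then
\begin{equation}\label{eq:eom}
H=\lambda\sum_{i,\bk}\sJ_{i\bk}\gamma_i\gamma_{\bk},
\qquad
\cL\gamma_i=-2\ii q\lambda\sum_{\bk}\sJ_{i\bk}\gamma_{\bk},
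\qquad
q\,q!\,\lambda^2=(-1)^{\frac q2}2^{-q}.
\end{equation}
Hence $\gamma_i^{(n)}\coloneqq\cL^n\gamma_i$ is Hermitian and is a fixed linear combination of trees with one leg. Write $X(t)=\e^{t\cL}X$ as a formal power series, and define
\begin{gather*}
\sG(t,s)=\frac1{2N}\sum_i\gamma_i(t)\gamma_i(s)=\sum_{a,b\geqslant0}\sG_{ab}\frac{t^as^b}{a!\,b!},\\
\sA(t,s)=\sG(t,s)+\sG(s,t),\qquad\Sigma(t,s)=\sG(t,s)^{q-1}+\sG(s,t)^{q-1}.
\end{gather*}
The next lemma is an operator form of the Kadanoff--Baym equation for the spectral function; see \cite{EKSS17} for its use in physics.

\begin{lemma}\label{lem:dyson}
We have
\begin{equation}\label{eq:dyson}
\partial_t\sA(t,s)\approx-\int_s^t\Sigma(t,r)\sA(r,s)\dd r.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:eom},
\[
\partial_t\sA(t,s)=-\frac{\ii q\lambda}N\sum_{i,\bk}\sJ_{i\bk}\{\gamma_{\bk}(t),\gamma_i(s)\}.
\]
Both entries of the anticommutator have an odd number of leaves. When we exchange them leaf by leaf, only terms with a new edge between the two entries survive. Each Taylor coefficient is therefore a combination of $Y_\alpha$, with $\alpha$ connected and the displayed node on a cycle.

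By Proposition~\ref{pro:ibp} and the Leibniz rule, we may replace the factor $\sJ_{i\bk}$ by the derivative with respect to $\sJ$ in the direction $(\overline{\sJ_{i\bk}\sJ_{\bj}})_{\bj}$. The derivative $H'$ of $H$ is $\lambda N^{1-q}$ times the signed sum of the $q!$ reorderings of $\gamma_i\gamma_{\bk}$. For $X$ independent of $J$, the derivative of $X(t)$ is $\ii\int_0^t[H'(r),X(t)]\dd r$.

In the resulting sum, each of the indices $i,k_1,\dots,k_{q-1}$ occurs in two factors and labels its own component, and the prefactor is of order $N^{-q}$. An edge between two of these components lowers their number. By Proposition~\ref{pro:norm}, factors belonging to different components therefore anticommute up to a total error $\prec N^{-1}$. In particular we may replace $H'$ by $q!\lambda N^{1-q}\gamma_i\gamma_{\bk}$, and we may make the replacements
\begin{align*}
\{[\gamma_i(r)\gamma_{\bk}(r),\gamma_{\bk}(t)],\gamma_i(s)\}&\ \to\ \{\gamma_{\bk}(r),\gamma_{\bk}(t)\}\{\gamma_i(r),\gamma_i(s)\},\\
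\{\gamma_{\bk}(t),[\gamma_i(r)\gamma_{\bk}(r),\gamma_i(s)]\}&\ \to\ -\{\gamma_{\bk}(r),\gamma_{\bk}(t)\}\{\gamma_i(r),\gamma_i(s)\}.
\end{align*}
The first is integrated from $0$ to $t$ and the second from $0$ to $s$, so
\[
\partial_t\sA(t,s)\approx\frac{q\,q!\,\lambda^2}{N^q}\int_s^t\sum_{\bk}\{\gamma_{\bk}(r),\gamma_{\bk}(t)\}\sum_i\{\gamma_i(r),\gamma_i(s)\}\dd r.
\]
The sum over $i$ equals $2N\sA(r,s)$. Grouping the factors by index in the same way gives
\[
N^{1-q}\sum_{\bk}\{\gamma_{\bk}(r),\gamma_{\bk}(t)\}\approx(-1)^{\frac q2-1}2^{q-1}\Sigma(t,r).
\]
By \eqref{eq:eom}, the constants multiply to $-1$.
\end{proof}

The equation removes the factors $N^\eps$ from our bounds. For a family of matrices $x=(x_i)$ put $|x|=\|\frac1{2N}\sum_ix_i^*x_i\|^{1/2}$. Then $\|\frac1{2N}\sum_ix_i^*y_i\|\leqslant|x||y|$ and $|PxQ|\leqslant\|P\||x|\|Q\|$. Let $\cG$ be the algebra of polynomials in the $\sG_{ab}$ with coefficients independent of $N$. It is stable under adjoints and under $\cL$, since
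\begin{equation}\label{eq:LG}
\sG_{ab}^*=\sG_{ba},\qquad\cL\sG_{ab}=\sG_{a+1,b}+\sG_{a,b+1}.
\end{equation}

\begin{lemma}\label{lem:apriori}
For $P,Q\in\cG$ and $n\geqslant0$, we have $\|P\|=O(1)$, $|[P,\gamma^{(n)}]|\to0$ and $\|[P,Q]\|\to0$.
\end{lemma}

\begin{proof}
We show by induction that $|\gamma^{(n)}|=O(1)$, starting from $\sG_{00}=\frac12$. Compare the coefficients of $t^{n-1}s^n$ in \eqref{eq:dyson}. On the left we find a positive multiple of $\sG_{nn}$. On the right, a term $t^ar^b$ of $\Sigma$ and a term $r^cs^e$ of $\sA$ contribute a multiple of $t^as^e(t^{b+c+1}-s^{b+c+1})$. Only $a,b,c<n$ and $e\leqslant n$ can occur. The induction hypothesis then gives $|\gamma^{(n)}|^2\leqslant C_n(1+|\gamma^{(n)}|)$, and the first claim follows.

The commutator $[\sG_{ab},\gamma_i^{(n)}]$ is $N^{-1}$ times a combination of connected diagrams with one leg. Hence $|[\sG_{ab},\gamma^{(n)}]|\prec N^{-1}$ by \eqref{eq:rowcol}. The Leibniz rule gives the second claim. Applying it to $P$ and $P^*$ gives $\|[P,\sG_{ab}]\|\to0$, and hence the third.
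\end{proof}

Fix $\beta>0$. Call a positive measure $\nu$ on $\mathbb R$ \emph{thermal} if all its moments are finite and $\nu(-\mathrm d\omega)=\e^{-\beta\omega}\nu(\mathrm d\omega)$. Convolutions of thermal measures are thermal. The next lemma reduces the scalar form of \eqref{eq:dyson} to the Schwinger--Dyson equation. Uniqueness for the latter is known \cite{He26}, and we include a short proof.

\begin{lemma}\label{lem:unique}
There is at most one thermal measure $\nu$ of mass $\frac12$ with the following property. If $m_n$ are its moments and
\[
g(t)=\sum_nm_n\frac{(-\ii t)^n}{n!},\qquad\cA(t)=g(t)+g(-t),\qquad\cS(t)=g(t)^{q-1}+g(-t)^{q-1},
\]
then, as formal power series,
\begin{equation}\label{eq:scalar}
\cA'(t)=-\int_0^t\cS(t-r)\cA(r)\dd r.
\end{equation}
\end{lemma}

\begin{proof}
We first show that the series converge. Let $\xi,\xi_1,\xi_2,\dots$ be independent with law $2\nu$, and consider the formal series
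\[
\varphi(t)=\E\cosh t\xi,\qquad\chi(t)=\E\sinh t|\xi|,\qquad\psi(t)=2^{2-q}\,\E\cosh t(\xi_1+\dots+\xi_{q-1}).
\]
Replacing $t$ by $\ii t$ in \eqref{eq:scalar} gives $\varphi'(t)=\int_0^t\psi(t-r)\varphi(r)\dd r$. Write $\preceq$ for coefficientwise comparison. We have $0\preceq\chi^2\preceq\varphi^2$, because $\varphi^2-\chi^2=\E\cosh t(|\xi_1|-|\xi_2|)$. Replacing each $\xi_j$ by $|\xi_j|$ and using the addition formula, we get
\[
\psi\preceq2^{2-q}\sum_{j\text{ even}}\binom{q-1}j\chi^j\varphi^{q-1-j}\preceq\varphi^{q-1}.
\]
Since $\int_0^t(t-r)^ar^b\dd r\preceq t^{a+b+1}$, it follows that $\varphi'\preceq t\varphi^q$. By induction on the degree, $\varphi\preceq(1-\frac{q-1}2t^2)^{-1/(q-1)}$. Thus $\nu$ has an exponential moment. The functions $\cA$ and $\cS$ are then analytic in a strip around $\mathbb R$, and \eqref{eq:scalar} holds for all real $t$. They are bounded on $\mathbb R$, and their Laplace transforms satisfy
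\[
\frac1{\widehat\cA(z)}=z+\widehat\cS(z),
\qquad
\widehat\cA(z)=\int\frac{2z}{z^2+\omega^2}\,\nu(\mathrm d\omega)>0\qquad(z>0).
\]

Let $\theta(\tau)=\int\e^{-\omega\tau}\nu(\mathrm d\omega)$ for $\tau\in[0,\beta]$, and let $z_k=(2k+1)\pi/\beta$. Since $\nu$ and $\nu^{*(q-1)}$ are thermal, we have $\theta(\beta-\tau)=\theta(\tau)$ and
\[
\int_0^\beta\theta(\tau)\sin(z_k\tau)\dd\tau=\widehat\cA(z_k),
\qquad
\int_0^\beta\theta(\tau)^{q-1}\sin(z_k\tau)\dd\tau=\widehat\cS(z_k).
\]
For two solutions, Parseval's identity gives
\[
0\leqslant\frac\beta2\int_0^\beta(\theta_1-\theta_2)(\theta_1^{q-1}-\theta_2^{q-1})\dd\tau
=-\sum_{k\geqslant0}\frac{(\widehat\cA_1(z_k)-\widehat\cA_2(z_k))^2}{\widehat\cA_1(z_k)\widehat\cA_2(z_k)}.
\]
Hence $\theta_1=\theta_2$, and so $\nu_1=\nu_2$.
\end{proof}

Let $\langle\cdot\rangle$ be the Gibbs state of $H$ at inverse temperature $\beta$. Since \eqref{eq:dyson} is nonlinear, we cannot simply take its expectation. We first condition on the values of the $\sG_{ab}$, as in the central decomposition of equilibrium states. A conditioning by measurements serves the same purpose in \cite{SZ26}.

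\begin{proposition}\label{pro:energy}
The measure of Lemma~\ref{lem:unique} exists. If $m_1(\beta)$ is its first moment, then $\langle H\rangle/N\to-m_1(\beta)/q$.
\end{proposition}

\begin{proof}
Let $E_j$ be the eigenvalues of $H$ and $\rho_j$ their Gibbs weights. For a Hermitian matrix $X$, written in the eigenbasis, the measure $\nu_X=\sum_{j,k}\rho_j|X_{kj}|^2\delta_{E_k-E_j}$ is thermal. Its $n$-th moment is $\langle X(-\ii\cL)^nX\rangle$. The moment sequences of thermal measures form a convex cone $\mathcal K$. This cone is closed under pointwise limits, because bounds on all moments give tightness and uniform integrability.

Take any subsequence along which $\langle P\rangle$ converges for all $P\in\cG$; such subsequences exist inside every subsequence. By Lemma~\ref{lem:apriori}, $\cG$ generates a commutative $C^*$-algebra in the bounded sequences of matrices modulo null sequences. Its spectrum is a compact set of arrays $g=(g_{ab})$, each of which satisfies \eqref{eq:dyson} exactly. There is a probability measure $\mathbb Q$ on this set with $\langle P\rangle\to\int P(g)\dd\mathbb Q$ for all $P\in\cG$.

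Let $P\in\cG$ be Hermitian. Since $\nu_P$ is thermal,
\[
\int\omega\tanh\frac{\beta\omega}2\dd\nu_P=\int\omega\dd\nu_P=\frac12\big\langle[P,-\ii\cL P]\big\rangle\to0.
\]
The mass and the fourth moment of $\nu_P$ are bounded, so $\langle(\cL P)^2\rangle=\int\omega^2\dd\nu_P\to0$. By linearity, every element of $\cL\cG$ vanishes on the support of $\mathbb Q$. By \eqref{eq:LG}, each $g$ in the support satisfies
\[
\sum_{a,b}g_{ab}\frac{t^as^b}{a!\,b!}=\sum_nm_n(g)\frac{(-\ii(t-s))^n}{n!},\qquad m_n(g)\coloneqq(-\ii)^ng_{0n}.
\]
Thus $m_0(g)=\frac12$ and the sequence $(m_n(g))_n$ solves \eqref{eq:scalar}.

We claim that this sequence belongs to $\mathcal K$. For Hermitian $P\in\cG$, consider the thermal measure $\frac1{2N}\sum_i\nu_{P\gamma_iP}$. In its $n$-th moment, expand $\cL^n(P\gamma_iP)$ by the Leibniz rule, and move all elements of $\cG$ out of the sum over $i$ by Lemma~\ref{lem:apriori}. The terms in which $\cL$ acts on $P$ vanish in the limit. Hence the moment tends to $\int P(g)^4m_n(g)\dd\mathbb Q$, and these limits form an element of $\mathcal K$. By the Stone--Weierstrass theorem, $P^4$ may be replaced by any nonnegative continuous function. Letting such a function concentrate at a point of the support proves the claim.

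By Lemma~\ref{lem:unique}, $m_1(g)=m_1(\beta)$ on the support of $\mathbb Q$, whatever the subsequence. Finally, $\sum_i\gamma_iH\gamma_i=(N-2q)H$ gives $-\ii\sG_{01}=-qH/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We have $p_N(0)=0$ and $p_N'(\beta)=-\langle H\rangle/N$. Moreover, $\|H\|/N=\|\sG_{01}\|/q$ is bounded. By Proposition~\ref{pro:energy} and dominated convergence,
\[
p_N(\beta)\to p_*(\beta)\coloneqq\frac1q\int_0^\beta m_1(b)\dd b.
\]
This holds along every admissible sequence, so the convergence is uniform on $\{K(J)\leqslant\log N\}$. For Gaussian couplings, Lemma~\ref{lem:gauss} then shows that $p_N(\beta)\to p_*(\beta)$ in probability. It also shows that $|p_N(\beta)|\leqslant\beta\|H\|/N$ is bounded in $L^2$. Hence $p_*=p_q$ by \eqref{eq:He}.

For the edge, note that
\[
0\leqslant-\frac{\lambda_{\min}(H)}N-\frac{p_N(\beta)}\beta\leqslant\frac{\log2}{2\beta}.
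\]
Let $N\to\infty$ and then $\beta\to\infty$. The statement on $\lambda_{\max}$ follows because $K(-J)=K(J)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
The algorithm rejects if some $|J_A|$ exceeds $N$. Otherwise it computes $K(J)$ up to an additive error $1$, and accepts if the result is at most $\log N$. The three matrices have size $N^{O(q)}$, and their entries are explicit polynomials of degree at most four. So $O(\log N)$ bits of each coupling and time $N^{O(q)}$ suffice. Part (ii) follows from Lemma~\ref{lem:gauss} and Markov's inequality. For (i), let $\eps_N$ be the supremum of the two errors over all $J$ with $K(J)\leqslant1+\log N$. If $\eps_N\not\to0$, some sequence of couplings contradicts Theorem~\ref{thm:det}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:moments}]
Fix an integer $p$. Then $K(J)^{2p}$ is at most the sum of $\Tr(X^*X)^p$ over the three matrices $X$ in its definition. This sum is a polynomial of degree $8p$. Once $k_N\geqslant8p$, its mean is the Gaussian one, which is at most $C_pN^{2q}(\log N)^p$ by Lemma~\ref{lem:gauss}. Since $p$ is arbitrary, there is $\eta_N\to0$ such that $K(J)\leqslant N^{\eta_N}$ with probability $1-o(1)$. Theorem~\ref{thm:det} applies uniformly on this event.
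\end{proof}

\section{Proof of the fermionic operator estimate}\label{sec:norm}

This section establishes Proposition~\ref{pro:norm} and Theorem~\ref{thm:op}. Consider
\[
X=\sum_{\bi\in[N]^f}T_{\bi}\otimes\gamma^1_{i_1}\cdots\gamma^f_{i_f},
\]
where the $T_{\bi}$ are scalar matrices with at most $n$ rows and columns. For disjoint $L,R\subset[f]$, the \emph{flattening}
\[
X^{L,R}=\sum_{\bi}|\bi_L\rangle\langle\bi_R|\otimes T_{\bi}\otimes\prod_{l\notin L\cup R}\gamma^l_{i_l}
\]
turns the fermions in $L$ into row indices and those in $R$ into column indices. In odd degree, this can be done at almost no cost. We first use this fact and prove it at the end of the section.

\begin{proposition}\label{pro:odd}
If $f$ is odd, then for every $\eps>0$,
\[
\|X\|\leqslant C_{f,\eps}\,n^\eps\max_{L\cup R\neq\emptyset}\|X^{L,R}\|.
\]
\end{proposition}

A \emph{marked tree} $\tau$ is a connected diagram with at least one vertex and no cycle, in which each leg is marked $+1$ (a row index) or $-1$ (a column index). Its value is then a matrix with operator entries. Let $h_u$ be the sum of the marks at the vertex $u$, and let $\Delta=\sum_u|h_u|$. Put $\Delta^*=2$ if $\Delta=0$ and $\tau$ has an edge, and $\Delta^*=\Delta$ otherwise. Since $q$ is even, $\Delta$ has the parity of the number of leaves.

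\begin{lemma}\label{lem:tree}
A marked tree with $v$ nodes and $f$ leaves satisfies, for every $J$ and $\eps>0$,
\[
\|Z_\tau\|\leqslant C_{\tau,\eps}\,N^{\frac14(f-(q-2)v+\Delta^*)+\eps}\,\|U\|^v.
\]
\end{lemma}

\begin{proof}
We use induction on the number of edges. A single leaf has norm $\sqrt N$, as claimed. A single node with $\Delta=0$ has norm $N^{-(q-2)/4}\|U\|$. Moving one index between rows and columns changes a norm by a factor of at most $\sqrt N$, and $\Delta/2$ such moves give any other marking. Assume now that $\tau$ has an edge.

Suppose that $f$ is odd. Then $\Delta\geqslant1$ and every leaf is attached to a node. Apply Proposition~\ref{pro:odd}, with $n=N^{O(1)}$. Each flattening is a marked tree in which $j\geqslant1$ leaves have been replaced by legs. It has fewer edges and $f-j$ leaves, and its $\Delta^*$ is at most $\max(\Delta+j,2)=\Delta+j$. The induction hypothesis gives the claim.

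Suppose that $f$ is even. Cut an edge, and give opposite marks to the two new legs. This produces marked trees $\tau_1,\tau_2$ on disjoint species. Their entries commute up to a fixed sign. For either choice of marks, $Z_\tau$ is therefore a product of $Z_{\tau_1}\otimes I$ and $I\otimes Z_{\tau_2}$, up to a sign and a reordering of indices. So $\|Z_\tau\|\leqslant\|Z_{\tau_1}\|\|Z_{\tau_2}\|$, and it suffices to find a cut with $\Delta_1^*+\Delta_2^*\leqslant\Delta^*$.

If $\Delta=0$, any cut works. Otherwise $\Delta\geqslant2$, and we pick a vertex $w$ with $h_w\neq0$. For an edge at $w$, let $\tau_1$ be the side containing $w$, and let $D_1+D_2=\Delta$ be the contributions of the two sides before the cut. We can choose the edge so that $w$ is the only vertex of $\tau_1$ or $D_1\geqslant2$. Indeed, if $w$ has several edges, at most one of them separates it from all the remaining contribution to $\Delta$. Mark the new leg at $w$ by $-\sgn h_w$. Then $\Delta_1^*=D_1-1$. Also $\Delta_2^*\leqslant D_2+1$, because $\Delta_2=0$ forces $D_2=1$.
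\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:norm} and Theorem~\ref{thm:op}]
The value of a diagram is, up to sign, the product of the values of its components. We may thus assume that $\alpha$ is connected and is not a circle. Choose a spanning tree, and cut every other edge into two new leaves. By Lemma~\ref{lem:species}(i), this does not decrease the norm. The result is a closed tree, for which $f=(q-2)v+2$ and $\Delta^*=2$. Lemma~\ref{lem:tree} bounds it by $CN^{1+\eps}\|U\|^v$, which proves the proposition. The theorem is the case of one node with $q$ leaves, combined with Lemma~\ref{lem:species}(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:odd}]
The matrix $\big(\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\big)$ has the same form as $X$, and $(X^*)^{L,R}=\pm(X^{R,L})^*$. We may therefore assume that $X=X^*$, with $n\times n$ coefficients, and that $\|X\|=1$. Let $\mu$ be the maximum in the statement; we may assume $\mu\leqslant1$. Write $\Tr_n$ for the trace over the coefficients only, and set $a_p=\|\Tr_nX^{2p}\|$. The norm of a positive block matrix is at most the sum of the norms of its diagonal blocks. Hence
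\begin{equation}\label{eq:ap}
n^{-1}\leqslant a_p\leqslant n.
\end{equation}
We claim that for all integers $k,r\geqslant1$,
\begin{equation}\label{eq:rec}
a_{2kr}\leqslant C_{f,k,r}\big(\mu a_r+n\mu^k\big).
\end{equation}
Iterating \eqref{eq:rec} $k$ times from $r=1$ and using \eqref{eq:ap} gives $n^{-1}\leqslant C_{f,k}\,n\mu^k$. This is the proposition with $\eps=2/k$.

To prove \eqref{eq:rec}, put $p=2kr$. Each of the $2p$ factors of $X^{2p}$ contributes $f$ fermionic letters. Let $\pi$ be a partial matching of these letters which only pairs letters of the same species. For $s\in\mathbb Z/2p\mathbb Z$, define
\[
W_s(\pi)=\sum_{\bi^1,\dots,\bi^{2p}}\Tr(T_{\bi^1}\cdots T_{\bi^{2p}})\,\delta_\pi\prod\gamma.
\]
Here $\delta_\pi$ equates the indices of matched letters. The product runs over the unmatched letters in cyclic order, starting with factor $s$.

The anticommutation relations allow us to reorder the unmatched letters. This costs the sign of the permutation, and creates boundedly many terms with strictly larger matchings, which can be reordered in turn. By cyclicity of the trace, $W_1(\emptyset)=W_2(\emptyset)=\Tr_nX^{2p}$. On the other hand, passing from $s=1$ to $s=2$ moves $f$ letters past $(2p-1)f$ letters, which is an odd permutation. For any prescribed starting points $s(\pi)$ we thus obtain
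\begin{equation}\label{eq:rosset}
2\Tr_nX^{2p}=\sum_{\pi\neq\emptyset}c_\pi W_{s(\pi)}(\pi),\qquad|c_\pi|\leqslant C_{f,p}.
\end{equation}

Suppose that $\pi$ touches $t\geqslant1$ factors. Reading from $s$, regard a letter matched to an earlier factor as a row index, and a letter matched to a later factor as a column index. Then $W_s(\pi)$ is $\Tr_n$ of a product of $2p$ flattenings of $X$, each tensored with an identity. A touched factor has norm at most $\mu$ and an untouched one has norm $1$. If $t>k$, this gives $\|W_s(\pi)\|\leqslant n\mu^k$.

If $t\leqslant k$, there is a cyclic run of at least $(4kr-k)/k\geqslant2r$ untouched factors. Choose $s(\pi)$ in its middle. Then $W_{s(\pi)}(\pi)=\Tr_n(X^rZX^r)$ with $\|Z\|\leqslant\mu$. The map $Z\mapsto\Tr_n(X^rZX^r)$ is completely positive, so its norm is attained at the identity and equals $a_r$. Inserting the two bounds in \eqref{eq:rosset} proves \eqref{eq:rec}.
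\end{proof}

\section{Proof of the integration by parts formula}\label{sec:ibp}

We return to a sequence with $K(J)\leqslant N^{o(1)}$ and prove Proposition~\ref{pro:ibp}. All leaves carry distinct species. Recall that a \emph{bridge} is an edge which lies on no cycle.

For $\sigma\in S_q$, let $\alpha_\sigma$ be obtained from $\alpha$ by deleting the nodes $u,w$ and gluing their half-edges according to $\sigma$, at $q$ \emph{junctions}. By \eqref{eq:cov},
\begin{equation}\label{eq:contr}
\cC_{uw}Y_\alpha=\sum_\sigma\sgn(\sigma)N^{c(\alpha_\sigma)-c(\alpha)-(q-1)}Y_{\alpha_\sigma}.
\end{equation}
We call a term \emph{leading} if its exponent is zero.

\begin{lemma}\label{lem:count}
For every diagram, $c(\alpha_\sigma)\leqslant c(\alpha)+q-1$. If equality holds, then every cycle through one of $u,w$ passes through both, and each of its two arcs becomes a cycle or a circle of $\alpha_\sigma$.
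\end{lemma}

\begin{proof}
The components containing $u$ or $w$ are replaced by those containing a junction, and there are at most $q$ of these. In the case of equality, the junctions lie in distinct components. Take a path which starts and ends in $\{u,w\}$ and otherwise avoids this set. Its two end half-edges lie in one component of $\alpha_\sigma$, so they form a single junction. One is thus at $u$, the other is at $w$, and the path closes up.
\end{proof}

By Proposition~\ref{pro:norm}, the non-leading terms are $\prec N^{-1}$, and they remain so after further contractions.

The next lemma uses anticommutation to remove bridges. Let $C$ be a connected diagram without leaves. An \emph{extension} of $C$ is a connected closed diagram obtained by matching the legs of $C$ with the legs of some disjoint connected diagrams, called \emph{blocks}. The \emph{size} of a block is its number of legs.

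\begin{lemma}\label{lem:blocks}
Let $\cO$ be a fixed real linear combination of the identity and of contractions between nodes of $C$, and let $k\geqslant0$. Consider the extensions $\alpha$ of $C$ with at least $k$ blocks of size two or more. If $\cO Y_\alpha\approx0$ for all those without blocks of size one, then $\cO Y_\alpha\approx0$ for all of them.
\end{lemma}

\begin{proof}
We use induction on the number of blocks of size one. Let $x$ be the value of such a block, and write $\cO Z_\alpha=\pm\sum_ix_iX_i$. Then $X_i=\sum_{\bj}\Theta_{i\bj}\gamma^1_{j_1}\cdots\gamma^f_{j_f}$ with $\Theta$ real and $f$ odd. In particular $X_i^*=\pm X_i$, with a sign independent of $i$. By \eqref{eq:rowcol},
\[
\|\cO Z_\alpha\|^2\prec N\Big\|\sum_i\{X_i,X_i\}\Big\|.
\]
Since $f$ is odd, the anticommutator is a sum of $f$ terms. In the $l$-th term, the two letters of species $l$ are replaced by a Kronecker delta. Lemma~\ref{lem:species}(ii) gives
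\[
\Big\|\sum_i\{X_i,X_i\}\Big\|\leqslant C_f\sum_{l=1}^f\Big\|\sum_{i,j}\widetilde X^{(l)}_{ij}X^{(l)}_{ij}\Big\|,
\]
where $X^{(l)}_{ij}$ is $X_i$ with the leaf $l$ turned into a leg labelled $j$, and $\widetilde X^{(l)}$ is a copy of it on new species.

Expand the contractions in $\widetilde X^{(l)}$ only. By Lemma~\ref{lem:count}, it is a combination of terms $N^{-a}Z_\zeta$, where $\zeta$ has two legs and $a\geqslant c(\zeta)-1$. Such a term contributes $\pm N^{-a}\cO Z_{\alpha'}$. Here $\alpha'$ is obtained from $\alpha$ by deleting the block $x$ and the leaf $l$, and joining the two free ends by $\zeta$.

If the legs of $\zeta$ lie in different components, then $c(\alpha')=c(\zeta)-1$ and the contribution is $\prec1$. Otherwise $\zeta$ has $c(\zeta)-1$ closed components, each $\prec N$. Removing them bounds the contribution by $\prec\|\cO Z_{\alpha''}\|$, where $\alpha''$ is an extension of $C$. In $\alpha''$ the block $x$ has disappeared, the block that contained $l$ has grown by one, and the other blocks are unchanged. Altogether,
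\[
\|\cO Y_\alpha\|^2\prec N^{-1}+\max_{\alpha''}\|\cO Y_{\alpha''}\|,
\]
and the induction hypothesis applies to each of the finitely many $\alpha''$.
\end{proof}

The matrices $\cT_U$ and $\cT_V$ enter only through the following estimate.

\begin{lemma}\label{lem:cs}
Let $W\in\{U,V\}$, and let $B$ be the value of a connected diagram with two legs. Let $(P_x)$ and $(Q_y)$ be families of operators, indexed by the rows and columns of $W_{ab}$, which generate commuting $*$-algebras. Suppose that $\sum P_x^*P_x$, $\sum P_xP_x^*$, $\sum Q_y^*Q_y$ and $\sum Q_yQ_y^*$ are all $\prec\Lambda$. Then
\[
\sum_{a,b,x,y}B_{ab}(W_{ab})_{xy}P_xQ_y\prec\sqrt N\,\Lambda.
\]
\end{lemma}

\begin{proof}
Put $X_{ab}=\sum_{x,y}(W_{ab})_{xy}P_xQ_y$. By \eqref{eq:rowcol} and Cauchy--Schwarz, it suffices to show that
\[
\sum_{a,b}X_{ab}^*X_{ab}=\sum_{x,x',y,y'}(\cT_W)_{xx',yy'}\,(P_x^*P_{x'})(Q_y^*Q_{y'})\prec\Lambda^2.
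\]
The row $(P_x^*P_{x'})$ and the column $(Q_y^*Q_{y'})$ have norm $\prec\Lambda$. Hence $\cT_W-\overline{\cT_W}$ contributes $\prec K(J)\Lambda^2$.

For $\overline{\cT_W}$, we group the indices as $(xy,x'y')$ instead. This gives a positive matrix with quadratic form $\theta\mapsto\sum_{a,b}\E\langle W_{ab},\theta\rangle^2$, where $\E$ is over Gaussian couplings. The covariance of the Gaussian tensor has norm $q!$. For $W=U$ each summand is therefore at most $CN^{-q/2}\|\theta\|_2^2$. For $W=V$ it is the variance of a quadratic form, and is at most $CN^{1-q}\|\theta\|_2^2$. As $q\geqslant4$, the regrouped matrix has norm $O(1)$. The column $(P_xQ_y)$ has norm $\prec\Lambda$, so this part also contributes $\prec\Lambda^2$.
\end{proof}

We say that a node $u$ is the centre of a \emph{figure eight} if it lies on two cycles with no other common vertex. We call two nodes $u,w$ \emph{partners} if their component consists of $u$, $w$ and $q$ disjoint connected diagrams with two legs, each joining $u$ to $w$. These $q$ diagrams are the \emph{strands}.

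\begin{lemma}\label{lem:local}
Let $\alpha$ be a closed diagram.
\begin{enumerate}
\item[(i)] If $\alpha$ contains a figure eight, then $Y_\alpha\approx0$.
\item[(ii)] If $u,w$ are partners and one of their strands is a wire, then $Y_\alpha\approx\cC_{uw}Y_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is connected. Recall that $\sJ=N^{-m/2}U$ entrywise, with $m=\frac q2-1$. Diagrams with two legs have an even number of leaves, so disjoint ones commute.

For (ii), let $B$ be a second strand. Split the other $2m$ strands into two groups of $m$, and let $P,Q$ be the products of their values. By antisymmetry,
\[
Z_\alpha-\cC_{uw}Z_\alpha=\pm N^{-m}\sum B_{ab}(V_{ab})_{xy}P_xQ_y.
\]
By \eqref{eq:rowcol}, Lemma~\ref{lem:cs} applies with $\Lambda=N^m$, and the right-hand side is $\prec\sqrt N$.

For (i), choose a connected spanning subgraph whose only cycles are the two given ones. Cut every other edge into two leaves, which does not decrease the norm by Lemma~\ref{lem:species}(i). We obtain an extension of the central node with two blocks of size two. By Lemma~\ref{lem:blocks} with $\cO=\mathrm{id}$, it suffices to treat one node with $k\geqslant2$ blocks, all of size at least two.

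If $k$ is even, or if some block has size at least three, the blocks can be split into two groups with at least $k$ legs each. The corresponding flattening of $\sJ$ has $\Delta\leqslant q-2k$, so its norm is $\prec N^{(1-k)/2}$ by Lemma~\ref{lem:tree}. Each block contributes $\sqrt N$ by \eqref{eq:rowcol}, and hence $Z_\alpha\prec\sqrt N$.

Otherwise $k=m+1$ is odd and all blocks have size two. Let $B$ be one of them, and split the others into two groups of $m/2$ with products $P,Q$. Then $Z_\alpha=\pm N^{-m/2}\sum B_{ab}(U_{ab})_{xy}P_xQ_y$. This is $\prec\sqrt N$ by Lemma~\ref{lem:cs} with $\Lambda=N^{m/2}$.
\end{proof}

In the absence of bridges, figure eights and partners are the only possibilities. This is a special case of Gallai's theorem on disjoint paths, with a short direct proof.

\begin{lemma}\label{lem:dichotomy}
If a node $u$ of a closed diagram meets no loop and no bridge, then it is the centre of a figure eight or it has a partner.
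\end{lemma}

\begin{proof}
Replace $u$ by $q$ terminals of degree one. As there is no bridge at $u$, no terminal is the only one in its component. Suppose that there is no figure eight at $u$, that is, no two disjoint paths join four distinct terminals. Then all terminals lie in one component, and we take a minimal tree containing them. If it had two branch vertices, deleting an edge between them would leave two disjoint paths joining terminals. So the tree consists of $q$ arms meeting at a vertex $w$. This vertex is a node, and the arms use all its edges.

Suppose that two arms are connected after deleting $w$, and take a shortest path between distinct arms. It yields a path joining two terminals which avoids $w$ and the other arms. Since $q\geqslant4$, two other arms form a disjoint path through $w$, a contradiction. Thus $w$ is a partner of $u$.
\end{proof}

For a set $S$ of nodes, let $\cE_S$ replace the product of the factors at $S$ by its Gaussian mean. By Wick's formula, for any $u\in S$,
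\begin{equation}\label{eq:wick}
\cE_S=\sum_{w\in S\setminus\{u\}}\cE_{S\setminus\{u,w\}}\,\cC_{uw}.
\end{equation}
Call $S$ \emph{saturated} if it is the vertex set of a family of disjoint cycles and meets no bridge. By Lemma~\ref{lem:count}, if $S$ is saturated and $u,w\in S$, then $S\setminus\{u,w\}$ is saturated in every leading term of \eqref{eq:contr}.

\begin{lemma}\label{lem:saturated}
If $S$ is saturated in the closed diagram $\alpha$, then $Y_\alpha\approx\cE_SY_\alpha$.
\end{lemma}

\begin{proof}
We use induction on $|S|$, the empty case being trivial. If a node of $S$ carries a loop, both sides vanish. Suppose that some $u\in S$ is the centre of a figure eight. Then $Y_\alpha\approx0$ by Lemma~\ref{lem:local}(i). Every $w\neq u$ misses one of the two cycles, so $\cC_{uw}Y_\alpha$ has no leading term. Hence $\cE_SY_\alpha\approx0$ by \eqref{eq:wick}.

Otherwise every node of $S$ has a partner, by Lemma~\ref{lem:dichotomy}. The partner of a node lies on every cycle through that node. Among the arcs of the given cycles which join two partners, choose a shortest one, with ends $u,w$. Its interior is the intersection of its cycle with one strand. Suppose that this interior contains a node $u'$. There are $q\geqslant4$ edge-disjoint paths from $u'$ to its partner, while only two edges leave the strand. The partner of $u'$ therefore lies in the strand, and hence in the interior of the arc. This contradicts minimality, so the arc is a single edge.

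Lemma~\ref{lem:local}(ii), and the induction hypothesis applied to the leading terms, now give
\[
Y_\alpha\approx\cC_{uw}Y_\alpha\approx\cE_{S\setminus\{u,w\}}\cC_{uw}Y_\alpha.
\]
Any node $w'\notin\{u,w\}$ is avoided by a cycle through $u$, formed from two strands. The other terms of \eqref{eq:wick} are therefore $\prec N^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:ibp}]
Let $C$ be a cycle through $u$, with vertex set $S$. By Lemma~\ref{lem:count}, $\cC_{uw}Y_\alpha\approx0$ for $w\notin S$. It remains to show that $\cO Y_\alpha\approx0$ for
\[
\cO=\mathrm{id}-\sum_{w\in S\setminus\{u\}}\cC_{uw}.
\]
We may assume that $\alpha$ is connected. It is then an extension of $C$, in which the chords of $C$ count as wires. By Lemma~\ref{lem:blocks} with $k=0$, we may assume that no block has size one, so that $S$ is saturated. Applying Lemma~\ref{lem:saturated} to $\alpha$ and to the leading terms of each contraction, we get
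\[
\cO Y_\alpha\approx\cE_SY_\alpha-\sum_{w\in S\setminus\{u\}}\cE_{S\setminus\{u,w\}}\cC_{uw}Y_\alpha,
\]
which vanishes by \eqref{eq:wick}.
\end{proof}

\appendix
\section{Auxiliary technical results}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:species}]
For (i), the projection $\Pi=\prod_j\frac12(1+\ii\gamma_j^l\gamma_j^{l'})$ commutes with the other species and satisfies $\Pi\gamma_j^l\gamma_k^{l'}\Pi=-\ii\delta_{jk}\Pi$. If $X'$ is the new operator, then $\Pi X\Pi=\pm\ii X'\Pi$. Multiplication by $\Pi$ is an injective $*$-homomorphism on the algebra of the other species. Hence $\|X'\|=\|X'\Pi\|\leqslant\|X\|$.

For (ii), a product of Majorana operators is a signed sum, over partial matchings, of Kronecker deltas times the antisymmetrized product of the unmatched letters. By (i), it suffices to bound the antisymmetrized version of the sum. Write $c(v)$ for the Clifford generator of a real vector $v$. Let $o_1,\dots,o_f$ be orthonormal and put $o=f^{-1/2}\sum_lo_l$. The vectors $e_{s_l}\otimes e_i\otimes o_l$, for $l\in[f]$ and $i\in[N]$, are orthonormal. Therefore $\sum_{\bi}\Theta_{\bi}\prod_lc(e_{s_l}\otimes e_{i_l}\otimes o_l)$ has norm $\|X\|$, and its products are already antisymmetric. Apply the trace-preserving conditional expectation onto the algebra generated by the $c(e_s\otimes e_i\otimes o)$. It does not increase norms, and it acts on antisymmetrized products by projecting each vector. The image is $f^{-f/2}$ times a copy of the antisymmetrized sum.
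\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
We use two standard inequalities. First, let $X=\sum_jg_jB_j$ be a Gaussian series of $d\times d$ matrices with $\|\E X^*X\|,\|\E XX^*\|\leqslant\sigma^2$. Then $\mathbb P(\|X\|\geqslant t)\leqslant2d\,\e^{-t^2/2\sigma^2}$ by \cite{Tro12}, so
\begin{equation}\label{eq:nck}
(\E\|X\|^p)^{1/p}\leqslant C_p\,\sigma\sqrt{\log2d}.
\end{equation}
Second, let $F$ be a polynomial map into a finite-dimensional normed space, and let $J'$ be an independent copy of $J$. The Maurey--Pisier inequality \cite{Pis86} states that
\begin{equation}\label{eq:mp}
\E\|F(J)-\overline F\|^p\leqslant(\pi/2)^p\,\E\|DF(J)[J']\|^p.
\end{equation}

The bound on $H$ is \eqref{eq:nck} with $\sigma^2\leqslant N$ and $d=2^{N/2}$. Next, $J$ has the law of $(q!)^{-1/2}$ times the signed sum of the $q!$ transposes of a tensor with independent standard Gaussian entries. Thus $U$ is a bounded combination of square matrices $G$ of size $N^{q/2}$, each with independent entries of variance $N^{-q/2}$. Hence $\|U\|$ is bounded in every $L^p$. So is $\|V\|$, since $\|V\|\leqslant\|U\|^2+\E\|U\|^2$.

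For a fixed block matrix $R=(R_{ab})$, the series $X=\sum_{a,b}G_{ab}\otimes R_{ab}$ satisfies
\[
\|\E X^*X\|=\frac1N\Big\|\sum_{a,b}R_{ab}^*R_{ab}\Big\|\leqslant\|R\|^2,
\]
and likewise for $XX^*$. Let $U'$ be built from $J'$. If $R$ has size $N^{O(1)}$, then \eqref{eq:nck} bounds $\sum_{a,b}U'_{ab}\otimes R_{ab}$ in $L^p$ by $C_p\|R\|\sqrt{\log N}$.

Up to the order of the tensor factors, $D\cT_U(J)[J']$ is a sum of two such terms with $R=U$. Similarly, $D\cT_V(J)[J']$ is a sum of four, with
\[
R_{ab}=\sum_eV_{ae}\otimes U_{be}\qquad\text{or}\qquad R_{ab}=\sum_eU_{ea}\otimes V_{eb}.
\]
Since $U_{ab}=-U_{ba}$, these are block products, and $\|R\|\leqslant\|U\|\|V\|$. Conditioning on $J$ and applying \eqref{eq:mp} completes the proof.
\end{proof}

\end{document}
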